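\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}
\newcommand{\nnpar}[1]{\vskip 10pt \noindent {\scshape #1}}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\IH}{\mathit{IH}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
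\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}

\begin{document}
\setcounter{tocdepth}{1}

\title[The $L^2$-cohomology of the invariant metric]{The
$L^2$-cohomology of the invariant metric on the universal abelian
variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zucker's conjecture, proved by Looijenga and by Saper and Stern,
identifies the $L^2$-cohomology of a pure Shimura variety with the
intersection cohomology of its Baily--Borel compactification.

We solve the corresponding problem for the universal abelian variety of
any relative dimension $g$, with the K\"ahler metric defined by the line
bundle of Jacobi forms. We prove that the Laplacian has a spectral gap,
and that the $L^2$-cohomology is an explicit sum of intersection
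cohomology groups of the Siegel varieties of genus at most $g$. Those of
genus less than $g$ occur with infinite multiplicity.

For $g=1$ we identify the infinite part, isometrically, with a space of
integrable b-divisors.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In \cite{Mum}, Mumford proved that the invariant metrics on a pure
Shimura variety compute Chern classes on its toroidal compactifications.
In \cite{Zu2}, Zucker conjectured that they also compute cohomology: the
square-integrable harmonic forms should represent the intersection
cohomology of the Baily--Borel compactification. He had settled the case
of curves in \cite{Zu1}, and the general case is due to Looijenga
\cite{Loo} and to Saper and Stern \cite{SS}. Thus both Chern--Weil
theory and Hodge theory, the two analytic foundations of Arakelov
geometry, survive the singularities of the invariant metric.

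For mixed Shimura varieties the singularities are worse. Burgos Gil,
Kramer and K\"uhn \cite{BKK} discovered that the line bundle of Jacobi
forms on the universal elliptic curve satisfies Chern--Weil theory only
after it is extended as a b-divisor, which involves all toroidal
compactifications at once. This was generalized to the universal abelian
variety by Botero, Burgos Gil, Holmes and de Jong \cite{BBHJ1}. General
frameworks were built by Xia \cite{Xia} and by Yuan and Zhang \cite{YZ},
and the height of the universal abelian variety was studied by Burgos
Gil and Kramer \cite{BK}.

These works concern Chern--Weil theory and intersection numbers. For
Hodge theory it is not even clear what the statement should be. The ring
of Siegel--Jacobi forms that ought to define the Baily--Borel
compactification is not finitely generated \cite{BBHJ2}. The only hint
is the notion of integrable b-divisor, which was introduced in
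\cite{BKK} by analogy with square-integrable functions.

In this paper we determine the $L^2$-cohomology of the universal abelian
variety $X\to Y_g$ over the Siegel variety of genus $g$ and level
$N\ge3$, for every $g$ and in every degree. The K\"ahler form is the
curvature of the invariant metric on the line bundle of Jacobi forms. We
prove that the differential has closed range, and that
\[
 H^k_{(2)}(X)\cong\bigoplus_{Q}\ \bigoplus_{j=0}^{\alt(Q)-1}
 \ell^2(\Psi_r)\otimes\IH^{k-d(Q)-2j}(Y_{g-r}^*,W_Q)
\]
(Theorem \ref{thm:main}). Here $Q=\{q_0>\dots>q_r\}$ runs over the
non-empty subsets of $\{1,\dots,g+1\}$, and
$\alt(Q)=q_0-q_1+q_2-\cdots$. The local system $W_Q$ and the shift
$d(Q)$ are explicit. The set $\Psi_r$ is a point for $r=0$ and is
countably infinite for $r\ge1$.

The terms with $r=0$ are what Zucker's conjecture and the Leray spectral
sequence would predict. The other terms make the $L^2$-cohomology
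infinite dimensional for every $g$. Nevertheless the Hodge
decomposition, the hard Lefschetz theorem and the $dd^c$-lemma hold
(Corollary \ref{cor:hodge}). For $g=1$ we turn the analogy of \cite{BKK}
into a theorem: the new classes are the integrable toroidal b-divisors
supported on the boundary, and the square of the $L^2$-norm is minus the
self-intersection (Theorem \ref{thm:bdiv}). We do not treat other mixed
Shimura varieties, and the interpretation by b-divisors is proved only
for $g=1$.

The proof has three steps. First, an iterated Fourier expansion, modeled
on that of Piatetski-Shapiro and Shalika \cite{Sha} for
$\mathrm{GL}_n$, reduces the problem to finitely many complexes on
solvable groups. Second, we show that these complexes have a spectral
gap and that their cohomology is pure. The reason is that the Laplacian
commutes with an algebra $\mathfrak{sl}_2$ whose nilpotent element is
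homotopic to zero by a bounded homotopy. Such an $\mathfrak{sl}_2$
appears for semi-flat K\"ahler metrics in Leung's work \cite{Leu}, the
use of a bounded homotopy is in the spirit of Gromov \cite{Gro}, and
purity is also central to Looijenga's proof. Third, purity reduces the
computation to an index. We evaluate it by truncating weights, as in
\cite{Zu2} and \cite{GHM}, and by Weyl's denominator formula for the
larger group $\Sp_{2g+2}$. Signed sums similar to the one that results
occur in Morel's work \cite{Mor}.

\section{The universal abelian variety}

The integers $g\ge1$ and $N\ge3$ are fixed throughout. In this section
we introduce the metric, the groups and the local systems that we need.

\nnpar{The invariant metric.}
Let $\HH_g$ be the Siegel upper half-space and
$\Gamma_g\subset\Sp_{2g}(\ZZ)$ the principal congruence subgroup of
level $N$. We write $Y_g=\Gamma_g\backslash\HH_g$ and denote by $Y_g^*$
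its Baily--Borel compactification. For genus zero both are a point. The
group $J=\Sp_{2g}(\RR)\ltimes\RR^{2g}$ acts transitively on
$D=\HH_g\times\CC^g$. The universal abelian variety is
\[
 \pi\colon X=\Gamma\backslash D\longrightarrow Y_g,\qquad
 \Gamma=\Gamma_g\ltimes\ZZ^{2g}.
\]
For $(\tau,z)\in D$, with $z$ a row vector, put
$\eta=\operatorname{Im}\tau$ and $y=\operatorname{Im}z$. The invariant
metric on Jacobi forms of weight and index one is
$\|f\|^2=|f|^2\det(\eta)\exp(-4\pi y\eta^{-1}y^t)$. With
$dd^c=\frac{i}{2\pi}\partial\bar\partial$, its first Chern form is
\[
 \omega=dd^c\big(4\pi y\eta^{-1}y^t-\log\det\eta\big).
\]
This is a $J$-invariant K\"ahler form on $D$, so it defines a complete
metric on $X$. Any other positive weight and index give a
quasi-isometric metric, and hence the same $L^2$-cohomology.

\nnpar{$L^2$-cohomology.}
We denote by $L^2(X)$ the complex of square-integrable complex forms on
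$X$. Here and below, the domain of $d$ consists of all the $L^2$-forms
whose distributional differential is $L^2$. The cohomology of this
complex is $H^*_{(2)}(X)$.

We use the language of Hilbert complexes \cite{BL}. Such a complex
\emph{has a gap} $\varepsilon>0$ if the spectrum of its Laplacian
$\Delta=dd^*+d^*d$ lies in $\{0\}\cup[\varepsilon,\infty)$. A gap exists
if and only if $d$ has closed range, and then the cohomology is
$\ker\Delta$. If the cohomology is finite dimensional, there is a gap,
and the Euler characteristic is the index of $d+d^*$ from even to odd
degrees. On a complete manifold, the smooth forms with compact support
are a core for $d$ and for $\Delta$ \cite{Che}.

An algebraic representation $W$ of $\Sp_{2h}$ defines a local system on
$Y_h$. It carries the metric induced by an \emph{admissible} scalar
product on $W$, that is, one for which the adjoint of a real symplectic
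matrix is its transpose. We will use Zucker's conjecture in the
following form.

\begin{theorem}[\cite{Loo}, \cite{SS}]\label{thm:zucker}
The cohomology of $L^2(Y_h,W)$ is isomorphic to the intersection
cohomology $\IH^*(Y_h^*,W)$ with middle perversity, placed in degrees
$0,\dots,h(h+1)$. In particular it is finite dimensional.
\end{theorem}

\nnpar{Subgroups of the Jacobi group.}
It is convenient to work inside $\Sp_{2g+2}(\RR)$. We write the points
of $\HH_{g+1}$ as
\[
 T=\begin{pmatrix}\ast&z\\ z^t&\tau\end{pmatrix},
\]
with rows and columns indexed by $0,\dots,g$. The Lie algebra contains
the matrices $M\in\mathfrak{gl}_{g+1}(\RR)$, which act by the vector
fields $MT+TM^t$. It also contains the real symmetric matrices $B$,
which act by translation. We have $[M,B]=MB+BM^t$. The positive roots
are $\epsilon_i-\epsilon_j$ for $i<j$, with root vector the elementary
matrix $M=E_{ij}$, and $\epsilon_i+\epsilon_j$ for $i\le j$, with a
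symmetric matrix as root vector. We write $e_j$ for the root vector
$M=E_{j-1,j}$ of $\epsilon_{j-1}-\epsilon_j$, and $z_j$ for the root
vector $B=E_{jj}$ of $2\epsilon_j$.

For $0\le r\le g$, let $G_r\cong\Sp_{2g-2r}(\RR)$ be the subgroup
belonging to the indices $r+1,\dots,g$. Let $H_r$ be the Heisenberg
group with roots $2\epsilon_r$ and $\epsilon_r\pm\epsilon_j$, $j>r$. Its
center is $Z_r=\exp(\RR z_r)$, and $V_r=H_r/Z_r$ is the standard
representation of $G_r$. Then $J=G_0\ltimes V_0$, and its action on $D$
is obtained by forgetting the entry $\ast$ of $T$. Inside $J$ we put
\[
 U_r=V_0H_1\cdots H_r,\qquad
 A_r=\{\diag(1,a_1,\dots,a_r,1,\dots,1)\mid a_i>0\},
\]
and $S_r=U_rA_r$. We set $a_0=1$. The group $G_r$ normalizes $U_r$ and
commutes with $A_r$.

When $r$ is fixed, we write $\fs=\fu\oplus\fa$ for the Lie algebra of
$S_r$. We give \emph{weight} one to $\epsilon_0,\dots,\epsilon_r$ and
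weight zero to the other $\epsilon_j$. This defines a grading of Lie
algebras
\[
 \fs=\fs^0\oplus\fs^1\oplus\fs^2 .
\]
The piece $\fs^0$ is spanned by $\fa$ and the root spaces of
$\epsilon_i-\epsilon_j$, $i<j\le r$. The roots of $\fs^1$ are
$\epsilon_i\pm\epsilon_j$, $i\le r<j$. Those of $\fs^2$ are
$\epsilon_i+\epsilon_j$, $i\le j\le r$, with $2\epsilon_0$ omitted. Put
\[
 \zeta=z_1+\dots+z_r\in\fs^2 .
\]
Let $o=(i1_g,0)\in D$. We identify the orbit $G_r\cdot o$ with
$\HH_{g-r}$.

\begin{lemma}\label{lem:tangent}
The following properties hold.
\begin{enumerate}[(i)]
\item The map $S_r\times\HH_{g-r}\to D$, $(s,x)\mapsto sx$, is a
diffeomorphism, and $S_r\cdot o$ is a complex submanifold. Thus $S_r$
has a left-invariant K\"ahler structure.
\item In $T_oD$, the space $\fa$, the root spaces of $\fu$ and
$T_o\HH_{g-r}$ are mutually orthogonal. The scalar product on $\fs$ is
admissible for $G_r$.
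\item The complex structure $I$ preserves $\fs^1$ and exchanges $\fs^0$
with $\fs^2$. For $M\in\fs^0$ we have $IM=[\zeta,M]$.
\end{enumerate}
\end{lemma}
\begin{proof}
The diffeomorphism comes from the Langlands decomposition of the
parabolic subgroup of $G_0$ with unipotent radical $H_1\cdots H_r$. The
projection to $\HH_{g-r}$ sends $T$ to its lower right block of size
$g-r$. It is holomorphic, and $S_r\cdot o$ is one of its fibers.

The space $T_oD$ consists of the complex symmetric matrices $(t_{ij})$
modulo the entry $t_{00}$. The metric is a linear combination of the
$|t_{ij}|^2$. At $o$, the element $M=E_{ij}$, with $i\le j$ and $j\ge1$,
gives the vector $\sqrt{-1}\,(E_{ij}+E_{ji})$, and a symmetric matrix
$B$ gives the vector $B$. This proves the orthogonality and the first
assertion of (iii). The group $G_r$ acts trivially on $\fs^0$ and
$\fs^2$. The space $\fs^1$ is an orthogonal sum of $r+1$ standard
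representations, each with a multiple of the standard scalar product.
This gives admissibility. Finally, $M\in\fs^0$ gives the vector
$\sqrt{-1}\,(M\zeta+\zeta M^t)$, so $M=I[M,\zeta]$.
\end{proof}

By part (i), the $a_j$ are functions on $D$. They are invariant under
$U_rG_r$.

\nnpar{The local systems.}
The following data enter the main theorem.

\begin{definition}\label{def:Q}
Let $Q=\{q_0>\dots>q_r\}$ be a non-empty subset of $\{1,\dots,g+1\}$,
with complement $\{p_1>\dots>p_h\}$, $h=g-r$. We denote by $W_Q$ the
irreducible representation of $\Sp_{2h}$ with highest weight
$(p_1-h,\,p_2-h+1,\dots,p_h-1)$. We put
\[
 \alt(Q)=\sum_{i=0}^r(-1)^iq_i,\qquad
 \sigma_r=\sum_{i=0}^r(g+1-i),\qquad d(Q)=\sigma_r-\alt(Q).
\]
Note that $\alt(Q)>0$. Finally, let
\[
 \Psi_r=\prod_{h=g-r+1}^{g}\Gamma_h\backslash(\ZZ^{2h}\setminus\{0\}).
\]
\end{definition}

\section{Fourier expansion of square-integrable forms}

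In this section we reduce the study of $L^2(X)$ to that of one complex
on each of the groups $S_0,\dots,S_g$.

\nnpar{Equivariant forms.}
Let $\mathbf n=(n_1,\dots,n_r)$ be a tuple of positive numbers, with
$n_1\in\ZZ$ and $n_j\in\frac1N\ZZ$ for all $j$. Let $\psi$ be the
character of $U_r$ whose differential sends $e_j$ to $2\pi in_j$, for
$1\le j\le r$, and vanishes on the other root spaces. It is fixed by
$G_r$ and is trivial on $\Gamma\cap U_r$. Put
$X_r=(\Gamma\cap U_rG_r)\backslash D$, so that $X_0=X$.

\begin{definition}
We consider the following complexes.
\begin{enumerate}[(i)]
\item $\cC_r(\mathbf n)\subset L^2(X_r)$ consists of the forms with
$u^*\alpha=\psi(u)\alpha$ for all $u\in U_r$.
\item For $r\ge1$ and $c\in\frac1N\ZZ$, the complex
$\cB_r(\mathbf n,c)\subset L^2(X_r)$ consists of the forms with
$u^*\alpha=\psi(u)\alpha$ for all $u\in U_{r-1}$, and
$\exp(tz_r)^*\alpha=e^{2\pi ict}\alpha$ for all $t\in\RR$.
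\item $\cT_r(\mathbf n)\subset L^2((\Gamma\cap U_r)\backslash S_r)$
consists of the forms with $u^*\alpha=\psi(u)\alpha$ for all $u\in U_r$.
\end{enumerate}
The conditions refer to the lifts of the forms to $D$ or $S_r$.
\end{definition}

\nnpar{The expansion.}

\begin{proposition}\label{prop:expansion}
The complex $L^2(X)$ is isometric to a Hilbert direct sum of complexes
of two kinds: a complex $\cC_r(\mathbf n)$ for each $0\le r\le g$ and
each element of $\Psi_r$, and a family of complexes
$\cB_r(\mathbf n,c)$ with $c\ne0$.
\end{proposition}
\begin{proof}
Let $\cB$ be $L^2(X)$ if $r=0$, and $\cB_r(\mathbf n,0)$ if $r\ge1$. The
forms in $\cB$ are invariant under $Z_r$, and $H_r$ fixes the
restriction of $\psi$ to $U_{r-1}$. Hence we can expand them in Fourier
series $\alpha=\sum_\kappa\alpha_\kappa$ with respect to the left action
of $V_r$. The lattice of periods is $\ZZ^{2g}$ if $r=0$, and
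$N\ZZ^{2g-2r}$ otherwise. The constant terms form $\cC_r(\mathbf n)$.

The group $\Gamma\cap G_r=\Gamma_{g-r}$ permutes the other terms. So
they are determined by one term $\alpha_\kappa$ in each orbit, and the
only further condition on this term is invariance under the stabilizer
of $\kappa$. The orbits are indexed by
$\Gamma_{g-r}\backslash(\ZZ^{2g-2r}\setminus\{0\})$. The group
$\Sp_{2g-2r}(\ZZ)$ normalizes $\Gamma$, fixes $\psi$ and is transitive
on primitive vectors. After translating by one of its elements, we may
assume that $d\kappa(e_{r+1})=2\pi in_{r+1}$ with $n_{r+1}>0$, and that
$d\kappa$ vanishes on the other root spaces of $V_r$. The stabilizer of
this character in $G_r$ is $G_{r+1}H_{r+1}$. Thus $\alpha_\kappa$ is a
form on $X_{r+1}$. By Parseval's identity and unfolding, the orbit
contributes $\int_{X_{r+1}}|\alpha_\kappa|^2$ to $\|\alpha\|^2$.

We now expand $\alpha_\kappa$ with respect to $Z_{r+1}$, which is
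central in $G_{r+1}H_{r+1}$. We obtain an isometry
\[
 \cB\cong\cC_r(\mathbf n)\oplus
 \widehat{\bigoplus_{\text{orbits}}}\ \
 \widehat{\bigoplus_{c\in\frac1N\ZZ}}
 \cB_{r+1}\big((\mathbf n,n_{r+1}),c\big).
\]
It respects the differentials and their domains, because $d$ commutes
with translations. For $r=g$ the group $V_r$ is trivial and only the
first summand is present. The result follows by applying this
decomposition successively to the summands with $c=0$.
\end{proof}

\nnpar{A homotopy.}
The vectors $e_1,\dots,e_r,z_r$ commute with $G_r$. Hence they define
vector fields on $D$, invariant under $S_rG_r$, whose flows are right
translations. We denote them by $v_1,\dots,v_{r+1}$, and we put
\[
 \lambda_j=2\pi in_j\frac{a_{j-1}}{a_j}\quad(1\le j\le r),\qquad
 \lambda_{r+1}=2\pi ic\,a_r^2 .
\]

\begin{lemma}\label{lem:homotopy}
Let $O\subset A_r$ be open. Let $f_1,\dots,f_{r+1}$ be smooth functions
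on $O$ with $\sum f_j\lambda_j=1$ and $|f_j|,|df_j|\le C$. On the forms
over $O$ with the equivariance of $\cB_r(\mathbf n,c)$, there is a
smooth pointwise operator $K$ such that
\[
 dK+Kd=1 .
\]
Its norm is bounded in terms of $C$ and $g$.

The same holds for $\cT_r(\mathbf n)$ if $f_{r+1}=0$. In this case $d$
may be replaced by $d+\vartheta\wedge$, with $\vartheta\in\fa^*$, and
$K$ preserves the weight and commutes with $G_r$.
\end{lemma}
\begin{proof}
We regard a form on $D$ as a function on $S_rG_r$ with values in
$\bigwedge T_o^*D$. This function transforms by a character $\psi'$ of
the normal subgroup $U_{r-1}Z_r$, and $\psi'$ is fixed by $U_rG_r$. Its
derivative along $v_j$ at a point $s$ is therefore multiplication by
$d\psi'(\Ad(s)v_j)=\lambda_j(s)$. So the Lie derivative along $v_j$ is
$\lambda_j+\ad^*v_j$. For $\xi=\sum f_jv_j$, Cartan's formula gives
\[
 d\iota_\xi+\iota_\xi d=1+R,\qquad
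 R=\sum_j\big(f_j\ad^*v_j+df_j\wedge\iota_{v_j}\big).
\]
Give $\epsilon_i$ the degree $r+1-i$ for $i\le r$, and the degree zero
for $i>r$. This grades $T_oD$, with $\fa$ and $T_o\HH_{g-r}$ in degree
zero and every $v_j$ in positive degree. Each term of $R$ strictly
lowers the induced degree on $\bigwedge T_o^*D$. Hence $R$ is nilpotent,
of order bounded in terms of $g$. Thus $1+R$ has a bounded inverse,
which commutes with $d$, and we take $K=\iota_\xi(1+R)^{-1}$.

The computation on $S_r$ is the same. The last assertions hold because
$\vartheta(\xi)=0$ and because $e_1,\dots,e_r$ lie in $\fs^0$.
\end{proof}

\begin{corollary}\label{cor:acyclic}
There is $\varepsilon>0$, depending only on $g$ and $N$, such that
$\Delta\ge\varepsilon$ on every $\cB_r(\mathbf n,c)$ with $c\ne0$.
\end{corollary}
\begin{proof}
The product $|\lambda_1|^2\cdots|\lambda_r|^2|\lambda_{r+1}|$ is a
constant, at least $(2\pi/N)^{2r+1}$. Hence
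$\sum|\lambda_i|^2\ge(2\pi/N)^2$ everywhere. The functions
$f_j=\bar\lambda_j/\sum|\lambda_i|^2$ therefore satisfy the hypothesis
of Lemma \ref{lem:homotopy} on all of $A_r$, with $C$ independent of
$\mathbf n$ and $c$. For $\alpha$ in the domain of $\Delta$ we obtain
\[
 \|\alpha\|^2=\langle K\alpha,d^*\alpha\rangle
 +\langle Kd\alpha,\alpha\rangle
 \le\|K\|\,\|\alpha\|\,(\|d^*\alpha\|+\|d\alpha\|).\qedhere
\]
\end{proof}

\nnpar{Separation of variables.}
The characters $a_{j-1}/a_j$, $1\le j\le r$, are coordinates on $A_r$.
So left translation by a suitable element of $A_r$ carries
$\cC_r(\mathbf n)$ to $\cC_r(1,\dots,1)$, and it multiplies all norms by
the same constant. In particular, the two Laplacians are unitarily
equivalent. From now on we take $\mathbf n=(1,\dots,1)$ and omit it from
the notation.

An element of $\cT_r$ is a sum of terms $\psi(u)f(a)\beta$, with
$\beta\in\bigwedge\fs^*$ a left-invariant form. The group $G_r$ acts on
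$\cT_r$ by conjugation. This action affects only $\beta$ and commutes
with $d$. By admissibility, there is a finite orthogonal decomposition
of complexes
\[
 \cT_r=\bigoplus_W W\otimes\cT_{r,W},
\]
where $W$ runs over irreducible representations of $G_r$ with admissible
scalar products.

\begin{proposition}\label{prop:product}
There is an isometry of complexes
\[
 \cC_r\cong\bigoplus_W L^2(Y_{g-r},W)\,\widehat\otimes\,\cT_{r,W},
\]
under which the Laplacian becomes $\Delta\otimes1+1\otimes\Delta$.
\end{proposition}
\begin{proof}
Write $D=S_r\times\HH_{g-r}$. An element $\gamma\in G_r$ acts by
$(s,x)\mapsto(\gamma s\gamma^{-1},\gamma x)$. By Lemma
\ref{lem:tangent}, the two factors are orthogonal at every point. Over
$x=\gamma o$, a vector $M\in\fs$ has length $|\Ad(\gamma^{-1})M|$. The
volume form of $S_r$ does not depend on $x$, because $G_r$ is
semisimple. Hence an element of $\cC_r$ is a form on $Y_{g-r}$ with
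values in the local system defined by $\cT_r$, with its admissible
metric, and $d$ is the differential of the tensor product. The domains
agree by completeness.
\end{proof}

\section{The $L^2$-cohomology of the invariant metric}

In this section we compute the cohomology of $\cT_r$ and deduce the main
theorem. Until that theorem, $r$ is fixed.

\nnpar{Purity.}
The grading of $\fs$ defines a weight on $\bigwedge\fs^*$, in which
$(\fs^i)^*$ has weight $i$. This gives an orthogonal grading of $\cT_r$.
The differential of a left-invariant form preserves the weight.
Moreover, the functions $\psi(u)f(a)$ are annihilated by the ideal
$\fs^1\oplus\fs^2$, so their differentials have weight zero. Therefore
$d$, $d^*$ and $\Delta$ preserve the weight.

\begin{proposition}\label{prop:purity}
The complex $\cT_r$ has a gap, and its harmonic forms of degree $k$ have
weight $k$.
\end{proposition}
\begin{proof}
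Let $\mathsf h$ be the operator ``weight minus degree''. It is the
derivation that acts by $-1$, $0$, $1$ on $(\fs^0)^*$, $(\fs^1)^*$,
$(\fs^2)^*$, and it commutes with $\Delta$. Let $\nu$ be the derivation
$\ad^*\zeta$. By Lemma \ref{lem:tangent}(iii), it maps $(\fs^2)^*$
isometrically onto $(\fs^0)^*$ and vanishes on the other two pieces.
Hence
\[
 [\nu^*,\nu]=\mathsf h,\qquad[\mathsf h,\nu]=-2\nu,\qquad
 [\mathsf h,\nu^*]=2\nu^* .
\]
By the representation theory of $\mathfrak{sl}_2$, the eigenvalues of
$\nu^*\nu$ are integers.

Since $S_r$ is K\"ahler, $\Delta$ commutes with the derivation induced
by $I$. It then commutes with each component of this derivation that is
homogeneous for the weight. Again by Lemma \ref{lem:tangent}(iii), the
components of weight $-2$ and $2$ are $\nu$ and $\nu^*$, up to sign.
These bounded operators preserve the smooth forms with compact support,
so they commute with the spectral projections of $\Delta$.

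On the other hand, $\zeta$ annihilates the functions $\psi(u)f(a)$. Thus
$\nu$ is the Lie derivative along the left-invariant vector field
$\zeta$, that is,
\[
 \nu=d\iota_\zeta+\iota_\zeta d .
\]
Choose $\varepsilon>0$ with $2\varepsilon|\zeta|<1$, and let $\cE$ be
the spectral subspace of $\Delta$ for the interval $[0,\varepsilon^2]$.
It is stable under $d$, $d^*$, $\nu$ and $\nu^*$. For $\alpha\in\cE$ we
have
\[
 \|\nu\alpha\|^2=\langle\iota_\zeta\alpha,d^*\nu\alpha\rangle
 +\langle\iota_\zeta d\alpha,\nu\alpha\rangle
 \le2\varepsilon|\zeta|\,\|\alpha\|\,\|\nu\alpha\| .
\]
So $\nu^*\nu$ has norm less than one on $\cE$, and it must vanish there.
Then $\nu$, $\nu^*$ and $\mathsf h$ vanish on $\cE$. But $d$ and $d^*$
change the eigenvalue of $\mathsf h$ by one and preserve $\cE$. Hence
they vanish on $\cE$ too, and $\cE=\ker\Delta$.
\end{proof}

\nnpar{An index formula.}
The diagonal torus of $\Sp_{2g+2}$ acts on $\fu$, because $\RR z_0$ is a
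root space. Put
\[
 \rho=\sum_{i=0}^r(g+1-i)\epsilon_i .
\]
For $m=(m_0,\dots,m_r)\in\ZZ^{r+1}$ we write
$e^m=e^{m_0\epsilon_0+\dots+m_r\epsilon_r}$. We define integers
$\chi(W,m)$ by the identity of characters
\begin{equation}\label{eq:chi}
 e^\rho\sum_p(-1)^p\ch{\textstyle\bigwedge^p}\fu^*
 =\sum_{W,m}\chi(W,m)\,e^m\ch W .
\end{equation}
The forms that contribute to $\chi(W,m)$ have weight
$\sigma_r-(m_0+\dots+m_r)$. We call $m$ \emph{positive} if
\[
 m_j+m_{j+1}+\dots+m_r>0\qquad\text{for }1\le j\le r .
\]
There is no condition on $m_0$.

\begin{proposition}\label{prop:index}
The cohomology of $\cT_{r,W}$ is finite dimensional, and
\[
 \sum_k(-1)^k\dim H^k(\cT_{r,W})\,t^{\sigma_r-k}
 =\sum_{m\ \mathrm{positive}}\chi(W,m)\,t^{m_0+\dots+m_r}.
\]
\end{proposition}
\begin{proof}
Let $\cT$ be the part of weight $k$ of $\cT_{r,W}$. Consider $d+d^*$ as
an operator from the degrees of $\cT$ that have the parity of $k$ to the
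other degrees. By Proposition \ref{prop:purity} it is surjective, with
kernel $H^k(\cT_{r,W})$. So it is semi-Fredholm. Its index, finite or
not, does not change under bounded perturbations of small norm
\cite[Chapter IV, \S5]{Kat}.

We use the coordinates $x_j=\log(a_j/a_{j-1})$ on $A_r$ and replace $d$
by
\[
 d_\delta=d-\delta\,(dx_1+\dots+dx_r)\wedge,
\]
with $0<\delta<1$ small. It suffices to show that $(\cT,d_\delta)$ has
finite dimensional cohomology, and that its Euler characteristic is the
sum of the $\chi(W,m)$ over the positive $m$ with
$m_0+\dots+m_r=\sigma_r-k$.

We first restrict to an orthant. Over any open subset of $\{x_j<1\}$,
the function $f_j=1/\lambda_j=e^{x_j}/2\pi i$ and its differential are
bounded. So the complex is acyclic there, by Lemma \ref{lem:homotopy}.
Put $O_j=\{x_1>0,\dots,x_j>0\}$. The covering of $O_{j-1}$ by $O_j$ and
$O_{j-1}\cap\{x_j<1\}$ has a partition of unity with bounded
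differentials, and hence a Mayer--Vietoris sequence. It shows that
restriction from $O_{j-1}$ to $O_j$ is a quasi-isomorphism. Thus we may
compute the cohomology over $O_r$.

The determinant of $\Ad(a)$ on $\fu$ is $a^{2\rho}$, so the volume form
of $S_r$ is a constant multiple of $a^{-2\rho}du\,dx$. We write forms as
sums of terms
\[
 \psi(u)\,a^\rho\,\varphi\wedge\beta ,
\]
where $\varphi$ is a form on $O_r$, square-integrable for the Lebesgue
measure, and $\beta\in\bigwedge\fu^*$ is left-invariant, of character
$e^{m-\rho}$ in the variables $\epsilon_0,\dots,\epsilon_r$. The form
$a^{\rho-m}\beta$ is the pull-back of a left-invariant form on $U_r$.
Hence $d_\delta$ is the sum of
\begin{equation}\label{eq:scalar}
 \varphi\longmapsto d\varphi+\sum_{j=1}^rc_j\,dx_j\wedge\varphi,
 \qquad c_j=m_j+\dots+m_r-\delta,
\end{equation}
of the Lie algebra differential of $\fu$, and of exterior multiplication
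by $\sum\lambda_je_j^*$. The last two operators are bounded over $O_r$
and raise the degree in $\bigwedge\fu^*$. The filtration by this degree
is thus a finite filtration by subcomplexes, whose graded pieces are
finite sums of the complexes \eqref{eq:scalar}.

No $c_j$ is zero. For $c\ne0$, the operator $d/dx+c$ on $L^2(0,\infty)$
has a bounded right inverse. It sends $f$ to
$\int_0^xe^{c(s-x)}f(s)\,ds$ if $c>0$, and to
$-\int_x^\infty e^{c(s-x)}f(s)\,ds$ if $c<0$. The kernel of $d/dx+c$ is
spanned by $e^{-cx}$ in the first case and is zero in the second. We use
these right inverses as homotopies, one variable at a time. It follows
that \eqref{eq:scalar} has cohomology $\CC$, in degree zero, if all the
$c_j$ are positive, and is acyclic otherwise. All the $c_j$ are positive
exactly when $m$ is positive. This proves the claim.
\end{proof}

\nnpar{A sum over signed permutations.}
Let $Q=\{q_0>\dots>q_r\}$ be a set of positive integers. A \emph{signed
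permutation} of $Q$ is a vector $m$ obtained from $(q_0,\dots,q_r)$ by
permuting the entries and changing some signs. We write $\sgn(m)$ for
the determinant of this transformation, and put
\[
 \Sigma_Q(t)=\sum_m\sgn(m)\,t^{m_0+\dots+m_r},
\]
where $m$ runs over the positive signed permutations of $Q$.

\begin{lemma}\label{lem:sum}
We have $\Sigma_Q(t)=t^{\alt(Q)}-t^{-\alt(Q)}$.
\end{lemma}
\begin{proof}
This is clear for $r=0$, and we argue by induction. Suppose that
$m_0=\pm q_i$ and put $Q_i=Q\setminus\{q_i\}$. Then $m$ is positive if
and only if $(m_1,\dots,m_r)$ is a positive signed permutation of $Q_i$
with positive sum. The part of $\Sigma_{Q_i}$ with positive exponents is
$t^{\alt(Q_i)}$. Hence
\[
 \Sigma_Q(t)=\sum_{i=0}^r(-1)^i\,(t^{q_i}-t^{-q_i})\,t^{\alt(Q_i)} .
\]
Put $s_i=\sum_{j<i}(-1)^jq_j-\sum_{j\ge i}(-1)^jq_j$. Then
\[
 s_{i+1}=\alt(Q_i)+(-1)^iq_i,\qquad s_i=\alt(Q_i)-(-1)^iq_i .
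\]
So the $i$-th term is $t^{s_{i+1}}-t^{s_i}$ and the sum telescopes.
Finally, $s_{r+1}=\alt(Q)=-s_0$.
\end{proof}

\begin{proposition}\label{prop:local}
The complex $\cT_{r,W}$ is acyclic unless $W=W_Q$ for a subset
$Q\subset\{1,\dots,g+1\}$ with $r+1$ elements. In that case its
cohomology has dimension one in the degrees
\[
 d(Q)+2j,\qquad 0\le j<\alt(Q),
\]
and vanishes in all other degrees.
\end{proposition}
\begin{proof}
The positive roots of $\Sp_{2g+2}$ are those of $\fu$, those of $G_r$,
and $2\epsilon_0$. Half their sum is $(g+1,g,\dots,1)$, and the Weyl
group acts by signed permutations. We divide Weyl's denominator formula
for $\Sp_{2g+2}$ by the one for $G_r$, and apply Weyl's character
formula for $G_r$. This gives
\[
 (1-e^{-2\epsilon_0})\,e^\rho
 \prod_{\alpha\text{ root of }\fu}(1-e^{-\alpha})
 =\sum_Q\pm\ch W_Q\sum_m\sgn(m)\,e^m .
\]
Here $Q$ runs over the subsets with $r+1$ elements, $m$ runs over all
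the signed permutations of $Q$, and the sign depends only on $Q$.

The left hand side is $1-e^{-2\epsilon_0}$ times \eqref{eq:chi}.
Multiplication by this factor commutes with discarding the terms for
which $m$ is not positive. We discard them and substitute
$e^{\epsilon_0}=\dots=e^{\epsilon_r}=t$. By Proposition \ref{prop:index}
and Lemma \ref{lem:sum},
\[
 (1-t^{-2})\sum_k(-1)^k\dim H^k(\cT_{r,W})\,t^{\sigma_r-k}
 =\pm\big(t^{\alt(Q)}-t^{-\alt(Q)}\big)
\]
if $W=W_Q$, and the left hand side is zero for every other $W$. The
result follows on dividing by $1-t^{-2}$.
\end{proof}

\nnpar{The main theorem.}

\begin{theorem}\label{thm:main}
Let $X$ be the universal abelian variety of relative dimension $g\ge1$
and level $N\ge3$, with its invariant K\"ahler metric.
\begin{enumerate}[(i)]
\item The complex $L^2(X)$ has a gap. In particular, $H^*_{(2)}(X)$ is
the Hilbert space of square-integrable harmonic forms.
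\item There is an orthogonal decomposition
$H^k_{(2)}(X)=\bigoplus_{r=0}^g\cH^k_r$ such that, in the notation of
Definition \ref{def:Q},
\[
 \cH^k_r\cong\ell^2(\Psi_r)\otimes
 \bigoplus_{\substack{Q\subset\{1,\dots,g+1\}\\ \#Q=r+1}}\
 \bigoplus_{j=0}^{\alt(Q)-1}\IH^{k-d(Q)-2j}(Y^*_{g-r},W_Q).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem \ref{thm:zucker} and Proposition \ref{prop:purity}, both
factors of each summand in Proposition \ref{prop:product} have a gap.
Hence $\cC_r$ has a gap, and its space of harmonic forms is
\[
 \bigoplus_W\IH^*(Y^*_{g-r},W)\otimes H^*(\cT_{r,W}).
\]
The second factor is given by Proposition \ref{prop:local}.

Now consider the decomposition of Proposition \ref{prop:expansion}. For
a given $r$, all the summands $\cC_r(\mathbf n)$ have the same spectrum.
By Corollary \ref{cor:acyclic}, the Laplacians of the other summands
have a common positive lower bound. This proves (i). We obtain (ii) by
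letting $\cH_r$ be the space of harmonic forms in the sum of the
$\cC_r(\mathbf n)$.
\end{proof}

\section{Interpretation and open questions}

We now draw some consequences of Theorem \ref{thm:main} and relate it to
b-divisors.

\nnpar{Hodge theory.}

\begin{corollary}\label{cor:hodge}
The space $H^*_{(2)}(X)$ satisfies the Hodge decomposition and the hard
Lefschetz theorem. Every closed square-integrable form of type $(p,q)$
is the sum of a square-integrable harmonic form and a form $dd^c\beta$,
with $\beta$ square-integrable of type $(p-1,q-1)$.
\end{corollary}
\begin{proof}
The first two statements hold for the square-integrable harmonic forms
on any complete K\"ahler manifold. By Theorem \ref{thm:main}(i), these
forms represent the cohomology and the Green operator $G$ is bounded. If
$\alpha$ is closed of type $(p,q)$, so is $G\alpha$. By the K\"ahler
identities, $\Delta G\alpha$ is then a constant multiple of
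$dd^c\Lambda G\alpha$, where $\Lambda$ is the adjoint of multiplication
by $\omega$.
\end{proof}

\nnpar{Comparison with the pure case.}
The complex $\cC_0$ consists of the forms that are invariant under
translation. It is the sum of the complexes $L^2(Y_g,R^j\pi_*\CC)$,
shifted by $j$. Hence
\[
 \cH_0^k\cong\bigoplus_j\IH^{k-j}(Y_g^*,R^j\pi_*\CC).
\]

\begin{corollary}
The following statements hold.
\begin{enumerate}[(i)]
\item For $k\le g$ we have $H^k_{(2)}(X)=\cH^k_0$.
\item For every even $k$ with $2g\le k\le g(g+1)$, the space
$H^k_{(2)}(X)$ is infinite dimensional.
\item Let $[p]\colon X\to X$ be multiplication by an integer $p\ge2$.
Then $\cH_0$ is the largest finite dimensional subspace of
$H^*_{(2)}(X)$ that is stable under $[p]^*$.
\end{enumerate}
\end{corollary}
\begin{proof}
For $r\ge1$ we have $\sigma_r\ge2g+1$ and
$\alt(Q)=q_0-\alt(Q\setminus\{q_0\})\le g$. So $d(Q)\ge g+1$, which
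gives (i). For $Q=\{g+1,g\}$, the representation $W_Q$ is trivial,
$\alt(Q)=1$ and $d(Q)=2g$. The group $\IH^{2j}(Y^*_{g-1},\CC)$ is not
zero for $0\le j\le g(g-1)/2$, which gives (ii).

The map $[p]$ is a finite covering with
$\omega\le[p]^*\omega\le p^2\omega$. So $[p]^*$ acts on $H^*_{(2)}(X)$,
and the trace shows that it is injective. It preserves $\cH_0$. A finite
dimensional stable subspace lies in the image of $[p^j]^*$ for every
$j$. The classes in this image involve only characters of $V_0$ that are
divisible by $p^j$. Hence the subspace involves only the trivial
character.
\end{proof}

\begin{remark}
For $g=2$, the spaces $\cH_1$ and $\cH_2$ lie in degrees $4$, $5$ and
$6$. By the Eichler--Shimura isomorphism, the cusp forms of weight three
for $\Gamma_1$, and their conjugates, occur infinitely often in degrees
$4$ and $6$. Those of weight four occur infinitely often in degree $5$.
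\end{remark}

\nnpar{Integrable b-divisors.}
Now let $g=1$, so that $X$ is the surface $E^0(N)$ of \cite{BKK}. The
set $\Psi_1$ consists of the pairs formed by a cusp and a non-zero
integer. By Theorem \ref{thm:main}, each pair contributes one line to
$\cH_1$, in degree two.

A \emph{toroidal model} is a surface obtained from the elliptic modular
surface $E(N)$ by successive blow-ups of double points of the boundary.
We describe it over the cusp $\infty$; the other cusps are conjugate to
this one. Let $q=e^{2\pi i\tau/N}$ and $b=y/\eta\in\RR/\ZZ$. At a
general point of a boundary component, $b$ tends to a rational number.
In this way the boundary components of all the models are indexed by
$\QQ/\ZZ$. The component $\Theta_b$ has multiplicity $\mu_b$ in the
fiber $q=0$, where $\mu_b$ is the denominator of $Nb$. On each model the
components form a cycle, and consecutive ones satisfy
$b'-b=1/(N\mu_b\mu_{b'})$.

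Thus a \emph{toroidal boundary b-divisor} with complex coefficients is
given, at each cusp, by a function $\varphi\colon\QQ/\ZZ\to\CC$:
\[
 D_\varphi=\sum_b\varphi(b)\,\mu_b\,\Theta_b .
\]
Under blow-ups of other points it is extended by pull-back. Following
\cite{BKK}, it is \emph{integrable} if the numbers
$D_\varphi\cdot\overline{D_\varphi}$, computed on the models, have a
finite limit. This is also the condition that defines the $L^2$-classes
of Boucksom, Favre and Jonsson \cite{BFJ}. The fiber has degree zero on
each of its components. So on a model, the cusp contributes
\[
 -\sum\mu_b\mu_{b'}\,|\varphi(b')-\varphi(b)|^2
 =-\frac1N\sum\frac{|\varphi(b')-\varphi(b)|^2}{b'-b},
\]
the sums being over consecutive components. The last sum is the square
of the $L^2$-norm of the derivative of the piecewise linear
interpolation of $\varphi$, and these derivatives form a martingale.
Hence $D_\varphi$ is integrable if and only if, at each cusp, $\varphi$
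extends to an absolutely continuous function on $\RR/\ZZ$ with
$\varphi'\in L^2$. In that case
\begin{equation}\label{eq:energy}
 D_\varphi\cdot\overline{D_\varphi}
 =-\frac1N\sum_{\text{cusps}}\int_0^1|\varphi'(b)|^2\,db .
\end{equation}
The constant functions correspond to the fibers. Let $\mathcal D$ be the
Hilbert space of integrable $D_\varphi$ with $\int_0^1\varphi=0$ at each
cusp, with squared norm $-D_\varphi\cdot\overline{D_\varphi}$.

Let $\theta(\eta)$ be a smooth function that vanishes for $\eta\le2$ and
equals one for $\eta\ge3$. For smooth $\varphi$ we put
\[
 \alpha_\varphi=\sum_{\text{cusps}}
 dd^c\big(-\theta(\eta)\,\varphi(b)\log|q|^2\big).
\]
For real $\varphi$, this is the first Chern form of a metric on the
trivial line bundle whose b-divisor is $D_\varphi$.

\begin{theorem}\label{thm:bdiv}
For $g=1$, the map $D_\varphi\mapsto[\alpha_\varphi]$, defined on
trigonometric polynomials without constant term, extends to an isometry
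of $\mathcal D$ onto $\cH^2_1$. Thus
\[
 H^2_{(2)}(E^0(N))\cong\CC^2\oplus\IH^1(Y_1^*,R^1\pi_*\CC)
 \oplus\mathcal D .
\]
\end{theorem}
\begin{proof}
Write $\tau=\xi+i\eta$, $z=x+iy$ and $\gamma=dx-b\,d\xi$. For the
function $f=-\varphi(b)\log|q|^2=\frac{4\pi}{N}\eta\,\varphi(y/\eta)$ we
compute
\[
 d^cf=-\frac1N\,(\varphi\,d\xi+\varphi'\gamma),\qquad
 dd^cf=\frac1N\,\varphi''\,\gamma\wedge db .
\]
The form $\gamma\wedge db$ is $J$-invariant and $X$ has finite volume,
so $\alpha_\varphi$ is square-integrable. The product
$\alpha_\varphi\wedge\overline{\alpha_\varphi}$ vanishes for $\eta\ge3$.
By Stokes' theorem and \eqref{eq:energy},
\begin{equation}\label{eq:cw}
 \int_X\alpha_\varphi\wedge\overline{\alpha_\varphi}
 =\frac1N\sum_{\text{cusps}}\int_0^1\varphi\,\overline{\varphi''}\,db
 =D_\varphi\cdot\overline{D_\varphi}.
\end{equation}

Take $\varphi=e^{2\pi inb}$, $n\ne0$, at one cusp, and $\varphi=0$ at
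the others. These functions give an orthogonal basis of $\mathcal D$.
The form $\alpha_\varphi$ lies in the summand $\cC_1$ indexed by this
cusp and $n$. Let $\alpha$ be its harmonic projection, which has type
$(1,1)$. It is primitive, because $\Lambda\alpha$ is a harmonic function
in the same summand and is therefore zero. On a K\"ahler surface this
implies $\|\alpha\|^2=-\int\alpha\wedge\bar\alpha$. By completeness, the
integral of a product of closed square-integrable forms depends only on
their classes. So \eqref{eq:cw} gives
\[
 \|\alpha\|^2=-D_\varphi\cdot\overline{D_\varphi}>0 .
\]
By Theorem \ref{thm:main}, these forms $\alpha$ are an orthogonal basis
of $\cH^2_1$.
\end{proof}

\begin{remark}
By \cite{BKK}, the b-divisor of $\theta_{1,1}^8$ differs from the
pull-back of its trace on $E(N)$ by $D_\varphi$, where
$\varphi(b)=-\frac4N\,s(1-s)$ and $s$ is the fractional part of $Nb$.
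After subtracting the mean of $\varphi$, we obtain from Theorem
\ref{thm:bdiv} a harmonic form whose squared norm is $16/(3N)$ times the
number of cusps. This is exactly the defect in Chern--Weil theory on
$E(N)$ that is computed in \cite{BKK} by means of Tornheim's series.
\end{remark}

\nnpar{Open questions.}
\begin{enumerate}
\item Does Theorem \ref{thm:main}(i) hold for every mixed Shimura
variety that is an abelian scheme over a pure one? The proof of
Proposition \ref{prop:purity} uses little beyond the structure of a
Siegel domain. Proposition \ref{prop:expansion}, however, uses that
$\Sp_{2g}(\RR)$ is transitive on the non-zero characters.
\item For $g\ge2$, we expect the spaces $\cH_r$ to consist of b-cycles
lying over the strata of $Y_g^*$ of genus $g-r$. It would be interesting
to describe them in terms of the ring of Siegel--Jacobi forms.
\item One can ask for the analogous result for $\bar\partial$-cohomology
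with values in Jacobi line bundles of non-zero index. This would be a
first step towards an arithmetic Riemann--Roch theorem on the universal
abelian variety.
\end{enumerate}

\end{document}
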